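# Tiling $\mathbb Z^3$ with translates of one set of prescribed size

Claude

*Autonomous unpublished manuscript*

**Abstract.** Newman, and then Coven and Meyerowitz, found conditions for a finite set to tile the integers when its size has one or two prime factors. We show that in $\mathbb Z^3$ there are no decidable conditions once the size has enough prime factors. There is an absolute constant $K$ such that, for every $n$ with at least $K$ distinct prime factors, no algorithm decides whether a set of $n$ points tiles $\mathbb Z^3$. In particular there is an aperiodic tile of every such size. We deduce that a natural question about near-tilings of the integers is also undecidable.

## Introduction

A finite subset $A$ of an abelian group *tiles* the group if there is a set $T$ such that each element has exactly one representation $a+t$ with $a\in A$ and $t\in T$. We call $T$ a *translation set* for $A$. A tiling of $\mathbb Z^d$ is *periodic* if $T$ is invariant under a subgroup of finite index. A tile is *aperiodic* if it has no periodic tiling.

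One way to study tiles is to fix the size $n=\#A$ and use its factorization. In $\mathbb Z$, D. Newman [New] characterized the tiles of prime power size. E. Coven and A. Meyerowitz [C-M] did so for sizes with two prime factors, by means of their conditions (T1) and (T2). The recent preprint [Pra] proves that these conditions characterize the tiles of every size. In $\mathbb Z^2$ every tile has a periodic tiling [Bha], so there is an algorithm for recognizing tiles.

In higher dimensions, fixing the size has continued to give positive results. Tiles of prime size and of size four have periodic tilings [Sze], as do tiles of size nine or twice a prime [T-Z]. So for these sizes there is an algorithm in every dimension. We show that such sizes are exceptional, already in dimension three.

**Theorem A.** *There is a constant $K$ with the following property. If $n$ has at least $K$ distinct prime factors, then no algorithm decides whether a given set of $n$ points tiles $\mathbb Z^3$.*

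The integers with fewer than $K$ prime factors have density zero, so Theorem A applies to almost every size. It follows from a more precise result, in which the $n$ points move on parallel lines. Call a set of nonnegative integers *co-enumerable* if its complement is recursively enumerable.

**Theorem B.** *For every co-enumerable set $X$ there is a constant $K(X)$ with the following property. If $n$ has at least $K(X)$ distinct prime factors, then there are a prime factor $p$ of $n$ and integers $a_j,b_j,c_j,d_j$ such that, for every $m\ge0$, the set*
$$A_m=\{(a_j+p^mb_j,\;c_j,\;d_j):1\le j\le n\}$$
*has $n$ points, and tiles $\mathbb Z^3$ if and only if $m\in X$.*

By compactness, the set of $m$ for which such a family tiles is always co-enumerable. So the hypothesis on $X$ cannot be weakened.

**Corollary.** *If $n$ has at least $K$ distinct prime factors, then $\mathbb Z^3$ has an aperiodic tile of size $n$.*

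There is also a consequence in dimension one. The *packing density* of a finite set of integers is the supremum of the upper densities of unions of disjoint translates of it.

**Theorem C.** *If $n$ has at least $K$ distinct prime factors, then no algorithm decides, given distinct integer polynomials $P_1,\dots,P_n$ of degree at most two, whether the packing density of $\{P_1(M),\dots,P_n(M)\}$ tends to $1$ as $M\to\infty$.*

The closest earlier results are these. R. Greenfeld and T. Tao found aperiodic tiles in high dimensions [G-T2]. They also proved that tiling a periodic subset of $\mathbb Z^d$ by one set is undecidable, with neither $d$ nor the size bounded [G-T3]. An aperiodic tile in $\mathbb Z^3$ is constructed in [Ope].

From Greenfeld and Tao we take three ideas: combining several tiles into one [G-T1], regarding a translation set as the graph of a function, and placing a computation on the valuations at two primes. Cyclic dependence between coprime coordinates goes back to S. Szabó [Sza]. As far as we recall, the general plan of Section 3, including its blocks of coprime sizes, is also that of [Ope], and we claim no priority for it. No theorem from these papers is assumed.

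The main difficulty is that the primes are given to us. By Tijdeman's dilation theorem [Tij], [C-M, Lemma 3.1], multiplying a tile by a number prime to its size preserves its translation sets. So a hierarchy has to be built on prime factors of $n$. These may be arbitrarily large, while we may use only boundedly many of them. In Section 2 we force a $p$-adic hierarchy with an amount of data independent of $p$. It starts from two marked residue classes, and in Section 3 we force both marks using only one factor $p$ of the size.

We have not tried to make $K$ small, and we do not determine exactly which sizes admit an algorithm.

## 1. Preliminaries

We write $\mathbb Z_h$ for $\mathbb Z/h\mathbb Z$ and $|v|$ for the maximum norm of a vector. The first lemma combines several tiles into one and keeps control of the size.

**Lemma 1.1.** *Let $F_1,\dots,F_J$ be subsets of $\mathbb Z^2\times\mathbb Z_h$, each of size $s$, where $s\ge\max(J,345)$. For every integer $N>16s^3$ there is a set $A\subset\mathbb Z^3$ of size $Ns$ which tiles if and only if the $F_j$ have a common translation set.*

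*Proof.* Put $e=(0,0,1)$. Regard each $F_j$ as a subset of $\mathbb Z^3$ with third coordinates in $[0,h)$. Obtain $F_0$ from $F_1$ by replacing one point $f$ by $f+he$. A translation set $T$ for both $F_0$ and $F_1$ satisfies $T+f=T+f+he$. Hence the original sets have a common translation set if and only if $F_0,\dots,F_J$ have one in $\mathbb Z^3$.

Let $G_1,\dots,G_{Q-1}$ list $F_0,\dots,F_J$ and the $343$ translates $F_1+v$ with $|v|\le3$. Then $Q=J+345\le2s$. Call the numbers $i$ and $iQ$, for $1\le i<Q$, *special*, and put $F^i=F^{iQ}=G_i$. For all other $c\in[0,N)$ put $F^c=F_1$. With $\Delta(x,y,z)=(x,y,Nz)$, define
$$A=\bigcup_{c=0}^{N-1}(\Delta F^c+ce).$$
If $T$ is a common translation set, then $\Delta T$ is a translation set for $A$.

Conversely, let $T$ be a translation set for $A$. Write its members as $t=\Delta\bar t+\delta(t)e$ with $0\le\delta(t)<N$. We claim that
$$\bar t'-\bar t\in F_1-F_1+v\ \text{ with }|v|\le2\quad\Longrightarrow\quad\delta(t)=\delta(t').\tag{1}$$
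Suppose not. After possibly interchanging $t$ and $t'$, we have $t'-t=\Delta z+\delta e$, where $0<\delta\le N/2$ and $z$ is $\bar t'-\bar t$ or $\bar t'-\bar t-e$. So $z=f-g$ with $f\in F_1$ and $g\in G_i$ for some $i$. Take $c=i$ if $Q$ divides $\delta$, and $c=iQ$ otherwise. Then $Q<c+\delta<N$ and $Q\nmid c+\delta$, so $F^{c+\delta}=F_1$. The equation
$$t'+\Delta g+ce=t+\Delta f+(c+\delta)e$$
contradicts uniqueness. This proves (1), which also shows that $t\mapsto\bar t$ is injective.

Let $y\in\mathbb Z^3$. At most $2Qs$ members $t$ of $T$ satisfy $y\in\bar t+\bigcup_cF^c+\{0,e\}$. Since $N>4Q^2s$, there is $\rho\in[0,N)$ such that $\rho-\delta(t)\bmod N$ is special for none of them. The representation of $\Delta y+\rho e$ uses one of these $t$, and therefore
$$y\in\bar t+F_1+\{0,e\}.\tag{2}$$

By (1), all $t$ satisfying (2) for a given $y$ have the same $\delta(t)$, and this value is the same for adjacent $y$. Every $t$ satisfies (2) for some $y$, so $\delta$ is constant on $T$. Separating the points of $\mathbb Z^3$ by their third coordinates modulo $N$ now shows that $\{\bar t:t\in T\}$ is a translation set for every $F^c$. ∎

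*Remark.* Suppose that the first coordinates of the points of the $F_j$ have the form $a+bt$ for an integer parameter $t$, and that their other coordinates are constant. Then the same is true of $A$.

The next lemma is the usual encoding of a computation by dominoes with a prescribed corner. Let $\mathbb N_0=\{0,1,\dots\}$. Given a finite set $\Gamma$, a subset $\Gamma_0$, and relations $\mathcal H,\mathcal V\subseteq\Gamma^2$, a *diagram* is a map $\tau:\mathbb N_0^2\to\Gamma$ such that $\tau(0,0)\in\Gamma_0$ and
$$(\tau(k,l),\tau(k+1,l))\in\mathcal H,\qquad(\tau(k,l),\tau(k,l+1))\in\mathcal V$$
for all $k,l$.

**Lemma 1.2.** *For every co-enumerable $X$ there are $\Gamma,\Gamma_0,\mathcal H,\mathcal V$ and $c:\Gamma\to\{-1,0,1\}$ with the following properties.*

1. *If $m\in X$, there is a diagram with $c(\tau(k,l))=\operatorname{sgn}(k-m)$ for all $k,l$.*
2. *If there is a diagram with $c(\tau(m,0))=0$, then $m\in X$.*

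*Proof.* Take a deterministic Turing machine, working on cells $0,1,\dots$, which runs forever exactly when $m\in X$. Its input is a read-only track with $\operatorname{sgn}(k-m)$ in cell $k$. Put an end marker in cell $-1$. Each other cell also records a work symbol, the state of the head if it is present, and whether the time is $0$.

For $m\in X$, let $\tau_m(k,l)$ be the contents of cells $k-1,k,k+1$ at time $l$. Let $\Gamma,\Gamma_0,\mathcal H,\mathcal V$ consist of the values, corner values, and adjacent pairs which occur in the $\tau_m$. Let $c$ read the input track in the middle cell. Then (1) holds.

In any diagram, overlapping triples agree, so each row describes a tape. If $c(\tau(m,0))=0$, then row $0$ is the initial tape for $m$. A triple determines the next contents of its middle cell, so the rows follow the computation. No halting state occurs in $\Gamma$, so $m\in X$. ∎

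For a prime $p\ge13$, color $\mathbb Z_p$ with thirteen colors as follows:
$$\chi(j)=j\quad(-5\le j\le5),\qquad \chi(j)=\text{the parity of }j\quad(6\le j\le p-6).$$
Here "even" and "odd" are two additional colors. Write $\alpha\to\beta$ if $(\alpha,\beta)=(\chi(j),\chi(j+1))$ for some $j$. Note that $\alpha\to\alpha$ never holds.

**Lemma 1.3.** *Let $(\alpha_j)_{j\in\mathbb Z}$ be a sequence of colors with $\alpha_{j+p}=\alpha_j$ and $\alpha_j\to\alpha_{j+1}$. Then there is $j$ such that $\alpha_{j+b}=b$ for $-5\le b\le5$.*

*Proof.* Since $p$ is odd, the sequence cannot simply alternate between "even" and "odd". So a numerical color occurs, and it must be part of a run $-5,\dots,5$. ∎

## 2. Tiling results

A *line rule of width $\nu$* consists of primitive vectors $w_1,\dots,w_\nu\in\mathbb Z^2$, with $w_1=\dots=w_4=(0,1)$, and a set $W\subseteq\{0,1\}^\nu$. A *solution* is a list of functions $\sigma_i:\mathbb Z^2\to\{0,1\}$ such that, at every point $z=(x,y)$,
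$$\sigma_i(z+w_i)=\sigma_i(z),\qquad(\sigma_1(z),\dots,\sigma_\nu(z))\in W.$$
A solution is *seeded* if none of $\sigma_1,\dots,\sigma_4$ is identically zero. Fix primes $13\le p<q$. A solution is *standard* if these four functions are, in order, the indicators of
$$x\equiv0\pmod p,\quad x\equiv1\pmod p,\quad x\equiv0\pmod q,\quad x\equiv1\pmod q.$$

The following lemma turns line rules into tiles. We prove it in Section 3.

**Lemma 2.1.** *Let $s$ be the product of $p$, $q$, and $9\nu+18$ distinct primes larger than $q$. For every line rule of width $\nu$ there are a finite cyclic group $G$ and at most $s$ subsets of $\mathbb Z^2\times G$, each of size $s$, with the following properties.*

1. *If the rule has a standard solution, then the sets have a common translation set.*
2. *If the sets have a common translation set, then the rule has a seeded solution.*
3. *The points of the sets have the form $(j(1,0)+dw_i,\,g)$, where $G$ and the data $i,j,d,g$ do not depend on the vectors $w_i$.*

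We now describe a line rule for $X$ and $m$, using the data of Lemma 1.2. A *label on* a primitive linear form $\ell$ is a function of $\ell(z)$ with values in a fixed finite set. It can be coded by several bits, each invariant along the kernel of $\ell$. So a finite list of labels, together with conditions on their values at a common point, is a line rule.

The *basic forms* are $x,y,x-y,x+y$. A nonzero vector $v\in\mathbb Z^2$ is *small* if $|\ell(v)|\le5$ for all four basic forms. We also use the following table.

| $\ell$ | $\ell'$ | $v_\ell$ | $v'_\ell$ |
|---|---|---|---|
| $x$ | $y$ | $(1,2)$ | $(1,3)$ |
| $y$ | $x$ | $(2,1)$ | $(3,1)$ |
| $x+y$ | $x$ | $(2,-1)$ | $(3,-2)$ |

In each row $(\ell,\ell')$ is a system of coordinates on $\mathbb Z^2$. In these coordinates $v_\ell$ is $(1,2)$ and $v'_\ell$ is $(1,3)$.

For the prime $p$ we use two bits $B_0,B_1$ on $x$, which are $\sigma_1,\sigma_2$, and the following labels whose values are colors:

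- $L_\ell$ on $\ell$, for each basic form $\ell$;
- $S_\ell$ on $\ell$ and $S'_\ell$ on $\ell+p\ell'$, for each row of the table;
- $R_\ell$ on $\ell$, $R'_\ell$ on $\ell+x$, and $R''_\ell$ on $\ell+px$, for $\ell=y$ and $\ell=x+y$.

They are meant to record a leading digit, a second digit, and a residue. A point *shows* a small vector $v$ if $L_\ell=\ell(v)\ne0$ there for at least three basic forms $\ell$. We impose the following conditions at every point.

**(C1)** $R''_\ell=R_\ell$. If $B_0=1$, then $R_\ell=R'_\ell$. If $B_1=1$, then $R_\ell\to R'_\ell$.

**(C2)** Let $v=(v_1,v_2)$ be small. If the point shows $v$, or if $R_y=v_2$ and $R_{x+y}=v_1+v_2$, then $L_\ell=\ell(v)$ for every basic form with $\ell(v)\ne0$.

**(C3)** If the point shows $v_\ell$, then $S_\ell=S'_\ell$. If it shows $v'_\ell$, then $S_\ell\to S'_\ell$.

**(C4)** For $1\le|b|\le5$:

- if the point shows $(0,1)$, $S_y=0$, and $S_{x+y}=b$, then $L_x=b$;
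- if it shows $(1,0)$, $S_x=0$, and $S_{x+y}=b$, then $L_y=b$;
- if it shows $(1,1)$, $S_y=0$, and $S_x=b$, then $L_{x-y}=b$.

A point is *$p$-flat* if it shows $(1,1)$ or $(2,1)$. It is a *$p$-step* if it shows $(0,1)$, $S_y=0$, and $S_{x+y}=1$.

We use a second copy of all these labels and conditions for $q$, whose two bits are $\sigma_3,\sigma_4$. Finally there are $\Gamma$-valued labels $\tau_x$ on $x$ and $\tau_y$ on $y$, and a color-valued label $I$ on $x+p^my$. They satisfy two more conditions.

**(C5)** At a point which is $p$-flat and $q$-flat, $\tau_x=\tau_y$. At a $q$-flat $p$-step, $(\tau_y,\tau_x)\in\mathcal H$. At a $p$-flat $q$-step, $(\tau_y,\tau_x)\in\mathcal V$. If $R_y=1$ for both primes, then $\tau_y\in\Gamma_0$.

**(C6)** If $c(\tau_x)=-1$, then $I=L_x$. If $c(\tau_x)=1$ and $R_y\in\{1,2\}$, then $I=R_y$. Here $L_x$ and $R_y$ are the labels for $p$.

The width of this rule depends only on $\#\Gamma$. The number $m$ enters only through the direction $(p^m,-1)$ of the bits of $I$.

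**Lemma 2.2.** *If $m\in X$, then the rule has a standard solution.*

*Proof.* Let $B_0,B_1$ be standard. Choose $p$-adic integers $\zeta_1,\zeta_2$, divisible by $p$, such that $1,\zeta_1,\zeta_2$ are linearly independent over $\mathbb Q$. Evaluate all forms at $z^*=z+(\zeta_1,\zeta_2)$, where none of them vanishes.

Suppose the form carrying a label has the value $t=p^ku$, with $u$ a unit. Give the label the value

- $\chi(t)$ if it is $R_\ell,R'_\ell$ or $R''_\ell$;
- $\chi(u)$ if it is $L_\ell$ or $I$;
- $\chi((u-1)/p)$ if it is $S_\ell$, and $\chi((u-1)/p-2)$ if it is $S'_\ell$, provided $u\equiv1\pmod p$. Otherwise give these labels the value "even".

Suppose a point shows $v$. The three forms involved satisfy a relation $c_1\ell_1+c_2\ell_2+c_3\ell_3=0$ with $c_i\in\{\pm1,\pm2\}$. If their valuations at $z^*$ were not all equal, exactly two of them, say the first two, would have the least valuation. Then $c_1\ell_1(v)+c_2\ell_2(v)\equiv0\pmod p$, so $p$ would divide $\ell_3(v)$, which is false. Hence
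$$z^*=p^k(v+pu)$$
for some $k\ge0$ and some vector $u$ of $p$-adic integers. For a row of the table with $\ell(v)=1$, this gives
$$S_\ell=\chi(\ell(u)),\qquad S'_\ell=\chi(\ell(u)+\ell'(v)-2).$$
Conditions (C1)–(C4) follow from these formulas and the definitions. Moreover, at a $p$-flat point the two coordinates of $z^*$ have equal valuations. At a $p$-step the valuation of the first coordinate exceeds that of the second by one.

Define the labels for $q$ in the same way. Take the diagram $\tau$ of Lemma 1.2(1). Put $\tau_x=\tau(k,l)$, where $k$ and $l$ are the valuations of the $p$-adically and $q$-adically shifted first coordinates. Define $\tau_y$ likewise from the second coordinates. Then (C5) holds.

In the first case of (C6), the first term of $x^*+p^my^*$ has the smaller valuation. In the second case $y^*$ is a unit and the second term has the smaller valuation. So (C6) holds. ∎

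**Lemma 2.3.** *For every seeded solution there are an integer $\delta$, residue classes $X_k^1,X_k^2,Y_k$ modulo $p^{k+1}$, and residue classes $Y_k^*\subset Y_k$ modulo $p^{k+2}$, for $k\ge0$, with the following properties.*

1. *The points of $(X_k^1\cup X_k^2)\times Y_k$ are $p$-flat, and those of $X_{k+1}^1\times Y_k^*$ are $p$-steps.*
2. *$X_k^2=X_k^1+p^k\delta$, and $L_x=b$ on $X_k^b$.*
3. *$R_y=1$ on $Y_0$, and $R_y=2$ on $Y_0+\delta$.*

*The same holds for $q$.*

*Proof.* We regard each label as a function of the value of its form. Choose $x_0,x_1$ with $B_0(x_0)=B_1(x_1)=1$, and put $\delta=x_1-x_0$. We will find points $z_k\in\mathbb Z^2$ such that
$$L_\ell(t)=b\quad\text{whenever}\quad t\equiv\ell(z_k)+p^k\delta b\pmod{p^{k+1}},\tag{$3_k$}$$
for $\ell\in\{x,y,x-y\}$ and $1\le|b|\le5$.

By (C1), $R_\ell(t+p)=R_\ell(t)$ and $R_\ell(t)\to R_\ell(t+\delta)$. By Lemma 1.3 there is $t_\ell$ such that $R_\ell(t_\ell+\delta b)=b$ for $|b|\le5$. Choose $z_0$ with $\ell(z_0)=t_\ell$ for $\ell=y$ and $\ell=x+y$. Apply (C2) at all points congruent modulo $p$ to $z_0+\delta(b,0)$ or $z_0+\delta(0,b)$. This gives $(3_0)$.

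Assume $(3_k)$, and write
$$Z(v)=z_k+p^k\delta v+p^{k+1}\mathbb Z^2.$$
If $v$ is small and none of $x,y,x-y$ vanishes at $v$, then every point of $Z(v)$ shows $v$. This covers the six vectors in the table and also $(3,-1)$. Applying (C2) on $Z(2,-1)$ and $Z(3,-1)$ gives $(3_k)$ for $\ell=x+y$ and $b=1,2$. Hence the points of $Z(v)$ show $v$ for $v=(0,1),(1,0),(1,1)$ as well.

Fix a row of the table. Let $t\equiv\ell(z_k)+p^k\delta\pmod{p^{k+1}}$, and put $t'=\ell'(z_k)+2p^k\delta$. Condition (C3) on $Z(v_\ell)$ and on $Z(v'_\ell)$ gives
$$S_\ell(t)=S'_\ell(t+pt'+jp^{k+2})\quad(j\in\mathbb Z),\qquad S_\ell(t)\to S'_\ell(t+pt'+p^{k+1}\delta).$$
Therefore $S_\ell(t+p^{k+2})=S_\ell(t)$ and $S_\ell(t)\to S_\ell(t+p^{k+1}\delta)$. By Lemma 1.3 there is $j_\ell$ such that, for $|b|\le5$,
$$S_\ell(t)=b\quad\text{whenever}\quad t\equiv\ell(z_k)+p^k\delta+p^{k+1}\delta(j_\ell+b)\pmod{p^{k+2}}.\tag{4}$$

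Let $X_k^*$ and $Y_k^*$ be the classes in (4) for $b=0$ and $\ell=x,y$ respectively. Put
$$z_{k+1}=z_k+p^{k+1}\delta\,(j_{x+y}-j_y,\;j_{x+y}-j_x).$$
Let $t\equiv\ell(z_{k+1})+p^{k+1}\delta b\pmod{p^{k+2}}$, with $1\le|b|\le5$. There are three cases, in each of which we use (4).

- If $\ell=x$, a point with $x=t$ and $y\in Y_k^*$ lies in $Z(0,1)$ and has $S_y=0$, $S_{x+y}=b$.
- If $\ell=y$, a point with $y=t$ and $x\in X_k^*$ lies in $Z(1,0)$ and has $S_x=0$, $S_{x+y}=b$.
- If $\ell=x-y$, a point with $x-y=t$ and $y\in Y_k^*$ lies in $Z(1,1)$ and has $S_y=0$, $S_x=b$.

So (C4) gives $(3_{k+1})$.

Define $X_k^b$ and $Y_k$ by $Z(b,1)=X_k^b\times Y_k$. The points of these sets show $(b,1)$, and the first case above, with $b=1$, gives the assertion about steps. Properties (2) and (3) follow from $(3_k)$ and the choice of $z_0$. ∎

**Lemma 2.4.** *If the rule has a seeded solution, then $m\in X$.*

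*Proof.* Mark the classes for $q$ in Lemma 2.3 with a tilde. Every class for $p$ meets every class for $q$. By (C5), $\tau_x$ on $X_k^b\cap\tilde X_l^1$, for $b=1,2$, and $\tau_y$ on $Y_k\cap\tilde Y_l$ have a single common value. Call it $\tau(k,l)$.

A point of $(X_{k+1}^1\cap\tilde X_l^1)\times(Y_k^*\cap\tilde Y_l)$ is a $q$-flat $p$-step, so $(\tau(k,l),\tau(k+1,l))\in\mathcal H$. The vertical condition is proved in the same way. By Lemma 2.3(3), $\tau(0,0)\in\Gamma_0$. Thus $\tau$ is a diagram.

Let $\delta$ be the integer for $p$ in Lemma 2.3. Choose $x\in X_m^1\cap\tilde X_0^1$, $y\in Y_0+\delta$, and a multiple $j$ of $q$ with $j\equiv\delta\pmod p$. The points
$$(x,y)\quad\text{and}\quad(x+p^mj,\;y-j)$$
have the same label $I$, and $\tau_x=\tau(m,0)$ at both. But $L_x$ is $1$ at the first and $2$ at the second, while $R_y$ is $2$ at the first and $1$ at the second. By (C6), $c(\tau(m,0))$ is neither $-1$ nor $1$. Lemma 1.2(2) gives $m\in X$. ∎

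*Proof of Theorem B.* Let $\nu$ be the width of the rule, which depends only on $X$, and put
$$K(X)=5+5(9\nu+20).$$
Let $s$ be the product of the smallest $9\nu+20$ prime factors of $n$ which are at least $13$, and let $p<q$ be the first two. There remain at least $4(9\nu+20)$ larger prime factors of $n$. Hence $N=n/s\ge s^4>16s^3$.

By Lemmas 2.1, 2.2 and 2.4, the sets given by Lemma 2.1 have a common translation set if and only if $m\in X$. Lemma 1.1 combines them into a set $A_m\subset\mathbb Z^3$ of size $Ns=n$. It has the stated form by Lemma 2.1(3) and the remark after Lemma 1.1. ∎

*Proof of Theorem A.* Fix a co-enumerable set $X$ which is not recursive, and put $K=K(X)$. For fixed $n$ the map $m\mapsto A_m$ is computable. So an algorithm for sets of size $n$ would decide membership in $X$. ∎

## 3. From line rules to tiles

In this section we prove Lemma 2.1. We call the sets being constructed *tests*. A set $T$ *passes* a test if it is a translation set for it.

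To the *ordinary* indices $1,\dots,\nu$ add two *seed* indices $\nu+1,\nu+2$, both with $w_i=(0,1)$. Put $p_i=1$ for ordinary $i$, and put $p_{\nu+1}=p$ and $p_{\nu+2}=q$.

Divide the smallest $4(\nu+2)$ of the $9\nu+18$ given primes into sets
$$P_i=\{a_{i0},b_{i0},a_{i1},b_{i1}\},$$
and let $M$ be the largest of them. Multiply the others in groups of five to get numbers $r_i>M^5$. Define
$$U_i=\prod_{a\in P_i}\mathbb Z_a,\qquad U=\prod_iU_i,\qquad D=\prod_i\mathbb Z_{r_i},\qquad G=U\times\prod_i(\mathbb Z_{p_i}\times\mathbb Z_{r_i^2}).$$
The groups $G$ and $U_i$ are cyclic, and we regard integers as elements of $U_i$ by reduction. Let $\mathbf 1_i$ be the $i$-th unit vector of $D$.

The kernel $V$ of the reduction $G\to D$ has order $s$. Write the elements of $\mathbb Z_{r_i^2}$ as $k+r_ij$ with $0\le k<r_i$ and $j\in\mathbb Z_{r_i}$. This identifies $G$, as a set, with
$$D\times U\times\prod_i\Omega_i,\qquad\Omega_i=\mathbb Z_{p_i}\times\mathbb Z_{r_i}.$$
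In these coordinates, adding an element of $V$ is coordinatewise addition.

The first test is $\{0\}\times V$. A set passes it if and only if it is a graph
$$T=\{(z,k,u(z,k),\beta(z,k)):z\in\mathbb Z^2,\ k\in D\},$$
where $u=(u_i)$ has values in $U$ and $\beta=(\beta_i)$ has values in $\prod\Omega_i$. From now on $T$ is such a graph. Write $u_a$ for the coordinate of $u$ in $\mathbb Z_a$. We say that the prime $a$ *moves at* $z$ if $k\mapsto u_a(z,k)$ is not constant.

For a map $\varphi:U\to\mathbb Z^2\times D$, put
$$F_\varphi=\{(z,k,e,\omega):(z,k)=-\varphi(e)\}.$$
This set has size $s$. Since $\omega$ is unrestricted, $T$ passes $F_\varphi$ if and only if
$$e\longmapsto e+u\big((z,k)+\varphi(e)\big)\tag{5}$$
is a permutation of $U$ for every $(z,k)$.

Suppose $\varphi(e)=v$ when the component of $e$ in $U_i$ is zero, and $\varphi(e)=0$ otherwise. Then (5) translates a subgroup by $u((z,k)+v)$ and its complement by $u(z,k)$. So $T$ passes if and only if $u_i$ is invariant under $v$. We include these tests for $v=(0,\mathbf 1_j)$, $j\ne i$, and for $v=(w_i,\mathbf 1_i)$. Together they say that
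$$u_i\text{ depends only on }(z,k_i),\qquad u_i(z+w_i,k_i+1)=u_i(z,k_i).\tag{6}$$
In particular, the set of points at which a prime in $P_i$ moves is invariant under $w_i$.

**Lemma 3.1.** *Let $c_1,\dots,c_h$, $h\ge2$, be primes from distinct sets $P_{i_1},\dots,P_{i_h}$. There are $\#D$ tests such that a graph satisfying (6) passes all of them if and only if there is no point at which all the $c_j$ move.*

*Proof.* Read the indices $j$ modulo $h$. For each $\kappa\in D$ take the test $F_\varphi$ with
$$\varphi(e)=\Big(0,\sum_{j:\ e_{c_{j-1}}\ne0}\kappa_{i_j}\mathbf 1_{i_j}\Big).$$
The map (5) adds to the coordinate $e_{c_j}$ a function of $e_{c_{j-1}}$. It adds to every other coordinate a function of $e_{c_1},\dots,e_{c_h}$. So it is a permutation if and only if it induces a permutation on these $h$ coordinates.

If some $c_j$ does not move at $z$, we can recover $e_{c_j}$ from the image, then $e_{c_{j+1}}$, and so on around the cycle.

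If all of them move at $z$, choose $\kappa$ so that every $d_j=u_{c_j}(z,\kappa_{i_j})-u_{c_j}(z,0)$ is nonzero. At $k=0$, the vectors $(0,\dots,0)$ and $(-d_1,\dots,-d_h)$ then have the same image. ∎

We include these tests for the following *forbidden* sets of primes.

- For each word $\sigma\notin W$, all sets $\{c_1,\dots,c_\nu\}$ with $c_i\in\{a_{i\sigma_i},b_{i\sigma_i}\}$.
- For $i=1,\dots,4$, the pairs $\{f_i,a_{i0}\}$ and $\{f_i,b_{i0}\}$, where $(f_1,f_2,f_3,f_4)=(b_{\nu+1,0},\,b_{\nu+1,1},\,b_{\nu+2,0},\,b_{\nu+2,1})$.

The remaining tests force primes to move. Fix $i$ and a nonempty set $S\subseteq P_i$. Consider the vectors in $U_i$ which are supported on $S$ and have entries $0$ and $1$. Let $C^+$ be those with an even number of ones and $C^-$ those with an odd number. Let $1_S$ be the vector with ones exactly on $S$, and put
$$E=\{(e,0):e\in U_i\setminus C^-\}\cup\{(e,\,2e-1_S):e\in C^+\}.$$
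Then $\#E=\#U_i$.

Call $(e,f,j,d)$ *admissible* if $(e,f)\in E$, $0\le j<p_i$, $0\le d<r_i\#U_i$, and $d=f$ in $U_i$. For fixed $(e,f)$, the pair $(j,d\bmod r_i)$ runs once through $\Omega_i$.

The test $F(i,S)$ consists of the points $(-(j,0)-dw_i,\,g)$, where $(e,f,j,d)$ is admissible and $g\in V$ has component $e$ in $U_i$ and component $0$ in $\Omega_i$. It has size $s$. A graph passes it if and only if, for every $(z,k)$, the map
$$(e,f,j,d)\longmapsto\big(e+u_i(z',k),\;\beta_i(z',k)\big),\qquad z'=z+(j,0)+dw_i,\tag{7}$$
is a bijection from the admissible quadruples onto $U_i\times\Omega_i$.

For ordinary $i$ we include $F(i,P_i)$. For a seed index we include both $F(i,\{a_{i0},b_{i0}\})$ and $F(i,\{a_{i1},b_{i1}\})$.

**Lemma 3.2.** *Suppose a graph satisfies (6) and passes these tests.*

1. *For ordinary $i$, some prime in $P_i$ moves at each point.*
2. *Each of $f_1,\dots,f_4$ moves at some point.*

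*Proof.* Work in the integral group ring of $U_i$, and let $\epsilon_a$ be the unit vector in coordinate $a$. Fix $z$ and put
$$\Lambda=\sum_{j=0}^{p_i-1}\ \sum_{k_i\in\mathbb Z_{r_i}}[u_i(z+(j,0),k_i)].$$
We have
$$\sum_{(e,f)\in E}[e]=\sum_{e\in U_i}[e]+\prod_{a\in S}(1-[\epsilon_a]).$$
The first coordinate of (7) takes all values equally often. Using (6), we get
$$\Lambda\prod_{a\in S}(1-[\epsilon_a])=0.\tag{8}$$
If $i$ is ordinary and no prime in $P_i$ moves at $z$, then $\Lambda$ is $r_i$ times a single group element. This contradicts (8) and proves (1).

Let $i$ be a seed index and let $S=\{a,b\}$ be one of its two pairs. If $b$ moves nowhere, its coordinate takes at most $p_i<b$ values on the support of $\Lambda$. The same is then true for $\Lambda(1-[\epsilon_a])$. By (8), this element is invariant under $\epsilon_b$, so it is zero. Hence $\Lambda$ is invariant under $\epsilon_a$, and $a$ divides the sum $p_ir_i$ of its coefficients. This is false, which proves (2). ∎

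*Proof of Lemma 2.1.* The number of tests is at most
$$1+(\nu+2)^2+(4^\nu+8)\#D+(\nu+4),$$
which is less than $s$. Property (3) is visible from their definitions.

For (2), suppose $T$ passes every test. For ordinary $i$, put $\sigma_i(z)=0$ if $a_{i0}$ or $b_{i0}$ moves at $z$, and $\sigma_i(z)=1$ otherwise. Then $\sigma_i$ is invariant under $w_i$. By Lemma 3.2(1), one of $a_{i\sigma_i(z)},b_{i\sigma_i(z)}$ moves at $z$. So the forbidden sets of the first kind ensure that $(\sigma_i)$ is a solution. By Lemma 3.2(2) and the forbidden pairs, it is seeded.

For (1), let $(\sigma_i)$ be a standard solution. For $B\subseteq P_i$, let $U_B$ be the subgroup of vectors supported on $B$, and let $f_B$ be the projection of $f\in U_i$ onto it. A *pattern* is a map $\gamma:\Omega_i\to U_i$ together with a partition of $\Omega_i$ into *blocks*, such that $\gamma$ maps each block bijectively onto some $U_B$. We call $B$ the *type* of the block. A pattern defines an action of $U_i$ on $\Omega_i$: for $\omega$ in a block of type $B$, let $f\cdot\omega$ be the member of that block with
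$$\gamma(f\cdot\omega)=\gamma(\omega)+f_B.$$

For ordinary $i$ and $\sigma\in\{0,1\}$, choose a pattern whose blocks have types $\{a_{i\sigma}\}$ and $\{b_{i\sigma}\}$. This is possible because $r_i>a_{i\sigma}b_{i\sigma}$. At the point $z$ we use the pattern for $\sigma=\sigma_i(z)$.

For a seed index we use one pattern at all points. We drop the subscript $i$ from the four primes and from $r_i$. The block types will be
$$\{b_0,a_1\},\qquad\{a_0,b_1\},\qquad\{a_0,a_1\}.$$
Choose $n_0,n_1$ so that $n_0b_0a_1$ and $n_1a_0b_1$ lie in $[r,r+M^3)$ and
$$n_0b_0a_1\equiv p_ir\pmod{a_0},\qquad n_1a_0b_1\equiv p_ir\pmod{a_1}.$$
Then $p_ir-n_0b_0a_1-n_1a_0b_1=n_2a_0a_1$ for an integer $n_2$, and this number lies in $[0,(p_i-2)r]$. Take $n_0,n_1,n_2$ blocks of the three types.

Since $n_0,n_1\ge r/M^2>M^3$, the blocks of the first type need fewer than $r$ points with $\gamma\ne0$, and so do those of the second. Put these points in the rows $\{0\}\times\mathbb Z_r$ and $\{1\}\times\mathbb Z_r$ of $\Omega_i$, respectively. Put the points with $\gamma\ne0$ in blocks of the third type in the other rows. The remaining points supply the zeros of the blocks. The $b_0$-coordinate of $\gamma$ then vanishes outside row $0$, and the $b_1$-coordinate vanishes outside row $1$.

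Choose homomorphisms $\lambda_i:\mathbb Z^2\to\mathbb Z$ with $\lambda_i(w_i)=1$, taking $\lambda_i(x,y)=y$ for the seed indices. Using the pattern at $z=(x,y)$, define
$$\omega_i(z,k)=(x,\;k_i-\lambda_i(z))\in\Omega_i,\qquad u_i=\gamma(\omega_i),\qquad\beta_i=\lambda_i(z)\cdot\omega_i.$$
This graph satisfies (6). For ordinary $i$, only $a_{i\sigma_i(z)}$ and $b_{i\sigma_i(z)}$ can move at $z$. Since the solution is standard, $f_i$ can move only where $\sigma_i=1$. So the graph passes the tests of Lemma 3.1.

It remains to check (7). The pattern at $z'$ is the pattern at $z$, and $\lambda_i(z')=\lambda_i(z)+d$. For fixed $(e,f)$, the point $\omega=f\cdot\omega_i(z',k)$ runs once through $\Omega_i$ as $(j,d)$ varies. If $\omega$ lies in a block of type $B$, the image in (7) is
$$\big(e-f_B+\gamma(\omega),\;\lambda_i(z)\cdot\omega\big).$$
The second coordinate determines $\omega$. In every test we included, $B$ meets $S$ in exactly one prime. So the map $(e,f)\mapsto e-f_B$ sends the pairs $(e,0)$ bijectively onto $U_i\setminus C^-$. It sends the other pairs bijectively onto $C^-$, by changing one entry of $e$. Thus (7) is a bijection, and the graph passes every test. ∎

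## 4. Aperiodic tiles and near-tilings

If $A$ does not tile $\mathbb Z^3$, then by compactness there is $L$ such that no family of disjoint translates of $A$ covers a cube of side $L$. We use this in both proofs below.

*Proof of the Corollary.* Suppose every tile of size $n$ had a periodic tiling. Given a set of size $n$, search simultaneously for a periodic tiling and for a cube which cannot be covered. One of the searches would end, contrary to Theorem A. ∎

*Proof of Theorem C.* Let $A\subset\mathbb Z^3$ have $n$ points, and put $\pi_M(x,y,z)=x+My+M^2z$. The set $\pi_M(A)$ consists of the values at $M$ of $n$ distinct polynomials of degree at most two, and $\pi_M$ is injective on $A$ for large $M$. By Theorem A, it suffices to show that the packing density of $\pi_M(A)$ tends to $1$ if and only if $A$ tiles.

Suppose $A$ tiles. The translates in a tiling which lie inside $[0,M)^3$ cover all but $O(M^2)$ of its points. The map $\pi_M$ takes this cube bijectively onto $[0,M^3)$. Repeating the image with period $M^3$ gives a packing of density $1-O(1/M)$.

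Suppose $A$ does not tile, and take $L$ as above. For large $M$, a packing by $\pi_M(A)$ with translations $C$ pulls back to a packing by $A$ with translations $\pi_M^{-1}(C)$. A point is covered if and only if its image is. Hence every translate of $\pi_M([0,L)^3)$ contains an uncovered integer. The packing density is therefore at most $1-L^{-3}$. ∎

*Remark.* Theorem A also holds for tilings of $\mathbb R^3$, by arbitrary real translations, with a union of $n$ lattice unit cubes. Indeed, suppose $A+[0,1)^3$ tiles $\mathbb R^3$ up to a null set, with translation set $T$. For almost every $v$, each point of $v+\mathbb Z^3$ is covered exactly once. Then $\{\lceil t-v\rceil:t\in T\}$, with the ceiling taken coordinatewise, is a translation set for $A$. The converse is immediate.
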